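# Formal degrees and the local Langlands parametrization over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split adjoint simple group over a local field of characteristic $p>0$. We prove the formal degree conjecture of Hiraga–Ichino–Ikeda on average over each finite fiber of the Genestier–Lafforgue parametrization, and we prove a version truncated by depth for every fiber. There is no hypothesis on $p$ or on the ramification of the parameter. In particular, the formal degree conjecture for $G$ follows from the predicted internal structure of $L$-packets. The proof computes, in two ways, a grading on the traces of Hecke functors.

## Introduction

The local Langlands correspondence for $\mathrm{GL}_n$ is characterized by the $L$-functions and $\epsilon$-factors of pairs. Scholze [Sch13], and Li-Huerta [LH21] in positive characteristic, prove it in two steps: they extract a parameter from geometry, and then they show that it has the correct local factors. Over a local function field $F$, the first step has been carried out for every reductive group $G$. Genestier–Lafforgue [GL17] attach a semisimple parameter $\varphi_\pi:W_F\to\widehat G$ to each irreducible smooth representation $\pi$ of $G(F)$, and it agrees with the parameter of Fargues–Scholze [LH23]. This paper concerns the second step.

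Assume from now on that $G$ is split, adjoint, and simple. The one local factor with a conjectural meaning for all such $G$, including $E_8$, is the adjoint $\gamma$-factor. The *formal degree conjecture* [HII08] predicts that a discrete series representation $\pi$ with parameter $\varphi$ has formal degree
$$
d(\pi)=\frac{\dim\rho_\pi}{\#S_\varphi}\,\lvert\gamma(0,\mathrm{Ad}\circ\varphi)\rvert. \tag{$\diamond$}
$$
Here $S_\varphi$ is the centralizer of the discrete parameter $W_F\times\mathrm{SL}_2\to\widehat G$ whose semisimplification is $\varphi$, and $\rho_\pi$ is the irreducible representation of $S_\varphi/Z(\widehat G)$ that should index $\pi$ in its packet. In particular, $d(\pi)$ should detect the Swan conductor of $\mathrm{Ad}\circ\varphi$.

The conjecture is known for $\mathrm{GL}_n$ [HII08] and for $p$-adic classical groups [ILM17, BP25], and these cases have been transferred to function fields, with $p$ odd for classical groups [Kri26]. See [Tak26] for $G_2$. It is also known for the explicit parametrizations of unipotent representations [FOS22] and of non-singular tame supercuspidals [Oha23]. These proofs use either a transfer to classical or general linear groups, or an explicit description of both $\pi$ and its parameter. Neither is available for the wild parameters of a group like $E_8$ when $p$ is small.

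Write $\Pi_\varphi$ for the set of discrete series $\pi$ with $\varphi_\pi=\varphi$. For $r\geq1$, we define in §1 a multiplicity $w_r(\pi)\ge0$, which vanishes if $\pi$ has depth greater than $r$. Once $r\geq2\operatorname{depth}(\pi)+2$, it equals $1$ if $\pi$ is generic and $0$ otherwise.

**Theorem A.** *Suppose that $\Pi_\varphi$ is nonempty. Then $\varphi$ is the semisimplification of a discrete parameter, and for every $r\geq1$,*
$$
\#Z(\widehat G)\sum_{\pi\in\Pi_\varphi,\ \operatorname{depth}\pi\le r}d(\pi)^2=\lvert\gamma(0,\mathrm{Ad}\circ\varphi)\rvert\sum_{\pi\in\Pi_\varphi}w_r(\pi)\,d(\pi).
$$
*In particular, if $\Pi_\varphi$ is finite, then*
$$
\#Z(\widehat G)\sum_{\pi\in\Pi_\varphi}d(\pi)^2=\lvert\gamma(0,\mathrm{Ad}\circ\varphi)\rvert\sum_{\pi\in\Pi_\varphi\text{ generic}}d(\pi).
$$

The last identity is ($\diamond$) averaged over the packet against Plancherel measure. Since $\sum_\rho(\dim\rho)^2=\#(S_\varphi/Z(\widehat G))$, it has the following consequence.

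**Corollary B.** *Suppose that $\Pi_\varphi$ has the expected structure: it has a unique generic member $\pi_0$, and there is a bijection $\pi\mapsto\rho_\pi$ onto $\mathrm{Irr}(S_\varphi/Z(\widehat G))$ with $d(\pi)=\dim\rho_\pi\cdot d(\pi_0)$. Then $(\diamond)$ holds for every $\pi$ in $\Pi_\varphi$.*

We do not prove that $\Pi_\varphi$ is finite or that it has this structure, so we do not obtain ($\diamond$) unconditionally for individual representations. Finiteness is known for large $p$ [CF26]. What we prove in general is the part of the conjecture that involves the $\gamma$-factor.

As in [LH21], we deduce our local theorem from a global identity between traces of test functions. We use two functions $f_r^{\mathrm{EP}}$ and $f_r^{\mathrm{Wh}}$ on $G(F)$, whose traces on a discrete series of depth at most $r$ are $\#Z(\widehat G)\,d(\pi)$ and $w_r(\pi)$. View $F$ as the local field of $\mathbb P^1$ at $0$. Let $\mathcal A=\bigoplus_\sigma\mathcal A_\sigma$ be V. Lafforgue's decomposition of the space of automorphic forms that have a simple supercuspidal type at a second place and are unramified elsewhere (see 2.1).

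**Theorem C.** *If $\sigma$ has Zariski dense image, then for every $r\ge1$,*
$$
\operatorname{tr}(f_r^{\mathrm{EP}}\mid\mathcal A_\sigma)=\gamma(0,\mathrm{Ad}\circ\sigma|_{W_F})\operatorname{tr}(f_r^{\mathrm{Wh}}\mid\mathcal A_\sigma).
$$

Where does the $\gamma$-factor come from? For a spherical Hecke operator $\Phi$, the trace of $f_r^{\mathrm{Wh}}\otimes\Phi$ on $\mathcal A$ is, up to a constant, the trace of Frobenius on a cohomology group $M$. We construct operators that create and delete a leg labelled by the adjoint representation, and from them a *number operator* $\mathcal N$ on $M$. The crucial point is that the creation operator extends across $0$ for the Whittaker test function, however wild the parameter may be. We then compute $\operatorname{tr}(\mathrm{Frob}\cdot q^{\mathcal N})$ twice.

* A commutation relation shows that $q^{\mathcal N}$ multiplies the contribution of $\sigma$ by $L^S(0,\mathrm{Ad}\circ\sigma)/L^S(1,\mathrm{Ad}\circ\sigma)$.
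* On the graded pieces of a filtration of $M$, the operator $\mathcal N$ is essentially the neutral element of an $\mathfrak{sl}_2$-triple. This shows that $q^{\mathcal N}$ turns $f_r^{\mathrm{Wh}}$ into $f_r^{\mathrm{EP}}$.

The global functional equation then gives Theorem C.

Several ideas come from elsewhere. Clifford relations arising from derived Satake were predicted in [BZSV24] and proved for geometric periods by Liu–Wang [LW25]; see [Wan26] for the adjoint $L$-function. Rotating a leg around a trace is standard in the theory of categorical traces [GKRV22]. The affine Weyl group action is due to Lusztig [Lus96] and Yun [Yun11], and Hecke operators on Higgs bundles are used to build an $\mathfrak{sl}_2$-triple in [HMMS22]. For $\mathrm{PGL}_2$, our identity is close to that of Jacquet–Zagier [JZ87].

### Outline

In §1, we introduce the two test functions. In §2, we introduce $\mathcal A$ and deduce Theorem A from Theorem C. The remaining sections prove Theorem C. In §3, we develop the Springer theory that we need in arbitrary characteristic. In §4, we construct the number operator. We evaluate it geometrically in §5 and spectrally in §6.

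### Notation

Let $\kappa$ be a field with $q$ elements, and let $F=\kappa(\!(t)\!)$. Fix a pinning of $G$ over $\kappa$ with Borel subgroup $B=TN$. Write $n$ for the rank, $m$ for $\dim N$, $\Lambda$ for the coroot lattice, $W_{\mathrm{aff}}=W\ltimes\Lambda$ for the affine Weyl group, and $\mathfrak a$ for $X^*(T)\otimes\mathbb C$. Let $\xi_0\in\mathfrak g^*$ be the sum of the simple root coordinates, and fix a nontrivial character $\psi$ of $\kappa$.

We write $G_{x,s}$ for Moy–Prasad subgroups. Let $K=G(\kappa[\![t]\!])$, with congruence subgroups $K_r$, and let $I\subset K$ be the standard Iwahori subgroup. For $r\ge1$, the groups $I_r$ and $I_{r+}$ are the preimages of $\mathfrak b$ and $\mathfrak n$ under $K_r\to K_r/K_{r+1}=\mathfrak g$. We set $I_0=I$, and $I_{0+}=I^+$ is its pro-unipotent radical. Haar measure is normalized by $\operatorname{vol}K_1=q^{-\dim G}$, and $\gamma$-factors use an additive character of conductor zero.

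Fix $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Cohomology is geometric, and traces on it are alternating sums.

## 1. Two test functions

In this section, we express formal degrees and Whittaker multiplicities as traces. The second expression is a form of Rodier's theorem [Rod75]. We give a proof that works for all $p$.

**1.1.** Let $\tau$ run over the faces of the standard alcove, including the alcove itself, and let $G_\tau$ be the corresponding parahoric subgroup. Define
$$
f_r^{\mathrm{EP}}=\sum_\tau\frac{(-1)^{\dim\tau}}{\operatorname{vol}G_\tau}\cdot\frac{\mathbf 1_{G_{\tau,r+}}}{\operatorname{vol}G_{\tau,r+}}.
$$
Its trace vanishes on irreducible representations of depth greater than $r$.

**Lemma.** *If $\pi$ is a discrete series of depth at most $r$, then $\operatorname{tr}(f_r^{\mathrm{EP}}\mid\pi)=\#Z(\widehat G)\,d(\pi)$.*

*Proof.* The coefficient system $\tau\mapsto\pi^{G_{\tau,r+}}$ on the building resolves $\pi$ [SS97, MS10]. By [Mey05, §7.7], $d(\pi)$ is the alternating sum, over $G(F)$-orbits of facets, of $\dim\pi^{G_{\tau,r+}}$ divided by the volume of the stabilizer of $\tau$. The parahoric subgroups generate a subgroup of index $\#Z(\widehat G)$, for which the closed alcove is a strict fundamental domain. ∎

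**1.2. Lemma.** *The opposite of $B$ is the only Borel subgroup whose nilradical is killed by $\xi_0$. Hence no nontrivial element of $N(\overline\kappa)$ fixes $\xi_0$.*

*Proof.* These Borel subgroups form a projective variety stable under the cocharacter $\rho^\vee$. Its fixed points are the $wB$ for which $w\mathfrak n$ contains no simple root space, so there is exactly one. A projective variety of positive dimension has at least two fixed points. ∎

**1.3.** View $\psi\circ\xi_0$ as a character of $I_{r+}$. Let $f_r^{\mathrm{Wh}}$ be $q^{-rm}$ times the associated idempotent, and set $w_r(\pi)=\operatorname{tr}(f_r^{\mathrm{Wh}}\mid\pi)$.

To study $w_r$, let $\psi_N$ be the character of $N(F)$ obtained by applying $\psi$ to the sum of the constant terms of the simple root coordinates. Let $x_s$ be the point of the apartment where every simple root equals $s$, and set $N_s=N(F)\cap G_{x_s,0}$. Let $N'$ be either $N(F)$ or $N(F)\cap G_{x_r,r}$, and in the second case assume $s\le r$. Then $N'\cap N_s$ is normal in $N_s$ and contains $N(F)\cap G_{x_s,s}$.

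For irreducible $\pi$, write $V_s$ for the space of $G_{x_s,s+}$-fixed vectors on which $N'\cap N_s$ acts by $\psi_N$. For small $\varepsilon>0$, we have $V_{s+\varepsilon}=V_s$ and $N_{s+\varepsilon}=N_s$.

**Lemma.** *For $s>\operatorname{depth}\pi$, the ratio $\dim V_s/[N_s:N'\cap N_s]$ is independent of $s$. If $N'=N(F)$, then averaging over $N_s$ gives an isomorphism $V_{s-\varepsilon}\to V_s$.*

*Proof.* Put $x=x_s$. Let $V$ be the space of $G_{x,s+}$-fixed vectors on which $N'\cap N_{s-\varepsilon}$ acts by $\psi_N$. Identify $G_{x,s}/G_{x,s+}$ with a sum of $T$-weight spaces of $\mathfrak g$. Under this group, $V$ decomposes into eigenspaces $V^\xi$, where $\xi$ agrees with $\xi_0$ on positive root spaces. Comparing affine roots gives $V^{\xi_0}=V_{s-\varepsilon}$.

The group $N_s/N_{s-\varepsilon}$ permutes the $\xi$ that occur. We claim that each of them is conjugate to $\xi_0$. Since $\pi$ is irreducible of depth less than $s$, there is a point $y$ of the building such that $\xi$ is trivial on $G_{x,s}\cap G_{y,s}$. Write $y=k(x+v)$ with $k\in G_{x,0}$ and $v\in X_*(T)_{\mathbb R}$. Then $k^{-1}\xi$ vanishes on the weight spaces where $v\geq0$. By the Bruhat decomposition of $G_{x,0}/G_{x,0+}$, some $N_s$-conjugate $\xi'$ of $\xi$ vanishes on the weight spaces where $v'\ge0$, for a Weyl conjugate $v'$ of $v$. As $\xi'$ is nonzero on each simple root space, $v'$ is strictly antidominant. Hence $\xi'=\xi_0$.

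By Lemma 1.2, the stabilizer of $\xi_0$ is trivial, so $V=\operatorname{Ind}_{N_{s-\varepsilon}}^{N_s}V_{s-\varepsilon}$. Both assertions follow by taking $\psi_N$-eigenvectors for $N'\cap N_s$. ∎

**1.4. Proposition.** *If $r\ge2\operatorname{depth}(\pi)+2$, then $w_r(\pi)=\dim\pi_{N(F),\psi_N}$.*

*Proof.* First take $N'=N(F)$. The $N_s$ exhaust $N(F)$. By the Iwahori factorization, the $(N_s,\psi_N)$-average of any given vector lies in $V_s$ for large $s$. Thus Lemma 1.3 gives $V_s\cong\pi_{N(F),\psi_N}$ for $s>\operatorname{depth}\pi$.

Next take $N'=N(F)\cap G_{x_r,r}$. Conjugating by $\rho^\vee(t^{-r})$ shows that $w_r(\pi)=\dim V_r/[N_r:N']$. By Lemma 1.3, we may compute this ratio at $s=\lfloor r/2\rfloor$ instead. There $N'$ contains all the non-simple root subgroups of $N_s$, so $N_s/(N'\cap N_s)$ is abelian. Because $G$ is adjoint, $T(F)\cap K_1$ permutes the extensions of $\psi_N|_{N'\cap N_s}$ to $N_s$ transitively. The ratio is therefore the multiplicity of $\psi_N|_{N_s}$, which we computed in the first paragraph. ∎

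## 2. Cusp forms with a simple supercuspidal component

We now turn to the global setting. We recall the properties of $\mathcal A$ and show that its local components at $0$ equidistribute. This reduces Theorem A to Theorem C.

**2.1.** Let $X=\mathbb P^1_\kappa$, let $\infty$ be a closed point of degree $d\geq2$, and put $S=\{0,\infty\}$ and $U=X\smallsetminus S$. At $\infty$, let $I^{++}$ be the Moy–Prasad subgroup following $I^+$ at the barycenter. Fix an *affine generic* character $\chi$ of $I^+/I^{++}$, that is, one that is nontrivial on every simple affine root group [GR10]. Write $\mathcal A$ for the space of smooth functions on $G(\kappa(X))\backslash G(\mathbb A)$ that are unramified on $U$ and transform by $\chi$ at $\infty$.

The gradients of the simple affine roots satisfy a linear relation with positive coefficients. Hence $\chi$ is nontrivial on the intersection of $I^+$ with the unipotent radical of any proper parabolic subgroup. Suppose that $E=\mathcal O(\lambda)$ with $\lambda$ dominant and $\langle\alpha,\lambda\rangle>2d+r$ for a simple root $\alpha$. The automorphisms of $E$ that are trivial to order $r+1$ at $0$ then realize such a unipotent radical to order $2$ at $\infty$. So $\mathcal A^{K_{r+1}}$ vanishes over $E$, as does every $\chi$-equivariant sheaf of this level. In particular, $\mathcal A$ is admissible. It consists of cusp forms.

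**2.2.** By [Laf18] and [GL17], we have $\mathcal A=\bigoplus_\sigma\mathcal A_\sigma$, where $\sigma$ runs over $\widehat G$-local systems on $U$. The parameter of each local component of $\mathcal A_\sigma$ is the semisimplified restriction of $\sigma$.

The representations containing $\chi$ are twists of a single simple supercuspidal. Their adjoint parameter is therefore that of the adjoint Kloosterman sheaf $\mathrm{Kl}$ of [HNY13] at its wild point. We use the following theorem, which Xu–Zhu [XZ22] prove for all $p$: *the local monodromy at this point is a simple wild parameter, so inertia has no invariants on $\mathrm{Kl}$.*

It follows that $\mathrm{Ad}\circ\sigma$ has no geometric invariants. By [Laf02], $\sigma$ is then pure of weight $0$ in every representation of $\widehat G$, since its weights define an element of the Lie algebra of its centralizer. By [Del80], its local restrictions are tempered parameters, and $L^S(s,\mathrm{Ad}\circ\sigma)$ is a polynomial in $q^{-s}$ that is nonzero at $s=1$. All of this remains true over finite extensions of $\kappa$.

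Choose a differential on $X$ with no zero or pole at $0$. The functional equation gives
$$
L^S(0,\mathrm{Ad}\circ\sigma)=C_\infty\cdot\gamma(0,\mathrm{Ad}\circ\sigma|_{W_F})\,L^S(1,\mathrm{Ad}\circ\sigma), \tag{2.1}
$$
where $C_\infty$ does not depend on $\sigma$.

**2.3.** We now let $d$ grow. Fix $f\in C_c^\infty(G(F))$ and a representation $V$ of $\widehat G$. Let $\Phi$ be either $1$ or the Hecke operator with eigenvalue $\operatorname{tr}(\mathrm{Frob}_x\mid V\circ\sigma)$, where $x\in U(\mathbb F_{q^e})$ and $e\le\sqrt d$.

**Lemma.** *There are constants $v_d>0$, independent of $f$ and $\Phi$, such that $\operatorname{tr}(f\otimes\Phi\mid\mathcal A)=v_d\big(f(1)\Phi(1)+O(q^{-d/3})\big)$.*

*Proof.* We may assume that $f$ is invariant under $K$-conjugation. Let $\vartheta$ be the character of the representation of $G(\mathcal O_\infty)$ induced from $\chi^{-1}$, divided by its degree. Up to a constant, the trace equals
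$$
\sum_E\frac1{\#\operatorname{Aut}E}\sum_\gamma f(\gamma)\Phi(\gamma)\vartheta(\gamma).
$$
Here $E$ runs over the $O(d^n)$ bundles allowed by 2.1, and $\gamma$ runs over rational automorphisms of $E$ that are regular at $\infty$. The terms with $\gamma=1$ give the main term. The summand is bounded by $q^{O(\sqrt d)}$ and is supported on $q^{O(\sqrt d)}$ cosets of $\operatorname{Aut}E$.

If $\gamma\not\equiv1$ at $\infty$, then $|\vartheta(\gamma)|$ is at most the proportion of Borel subgroups over $\mathbb F_{q^d}$ that contain $\gamma$. This is $O(q^{-d})$.

Suppose instead that some $\gamma\ne1$ is congruent to $1$ at $\infty$. A nonzero entry of $\mathrm{Ad}(\gamma)-1$ shows that some root line bundle of $E$ has degree at least $d/2-O(\sqrt d)$. So the image of $\operatorname{Aut}E$ in $G(\mathbb F_{q^d})$ has at least $q^{d/2-O(\sqrt d)}$ elements, and such $\gamma$ make up a proportion at most $q^{-d/2+O(\sqrt d)}$ of each coset. ∎

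**2.4. Lemma.** *Fix $r$, and weight each $\sigma$ by $\dim\mathcal A_\sigma^{K_{r+2}}$. The proportion of $\sigma$ with Zariski dense image tends to $1$ as $d\to\infty$.*

*Proof.* Let $V$ be an irreducible representation of $\widehat G$, and put
$$
A_e(\sigma)=q^{-e}\sum_{x\in U(\mathbb F_{q^e})}\lvert\operatorname{tr}(\mathrm{Frob}_x\mid V\circ\sigma)\rvert^2.
$$
These numbers are bounded. Only finitely many Bernstein components occur at $0$, so the conductor of $\sigma$ is $O(d)$. Thus $A_e(\sigma)=\sum_i\lambda_i^e+O(dq^{-e/2})$, where $|\lambda_i|=1$ and at least $\dim\operatorname{End}(V\circ\sigma)$ of the $\lambda_i$ equal $1$.

Put $e_0=\lfloor\sqrt d\rfloor$. Positivity of the Fejér kernel gives
$$
\frac2{e_0}\sum_{e=1}^{e_0}\Big(1-\frac e{e_0}\Big)A_e(\sigma)\geq\dim\operatorname{End}(V\circ\sigma)-o(1).
$$
By Lemma 2.3, the average of the left side over $\sigma$ tends to $1$, because spherical Plancherel measure tends to Sato–Tate measure as $e$ grows. So $V\circ\sigma$ is irreducible for almost all $\sigma$.

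Taking $V=\widehat{\mathfrak g}$ shows that almost every image is finite or dense. Taking $\dim V$ larger than the constant in Jordan's theorem excludes finite images. ∎

**2.5.** *Proof that Theorem C implies Theorem A.* Consider the finitely many components of the variety of semisimple parameters that arise from representations with $K_{r+2}$-fixed vectors. Inside them, let $\mathcal T$ be the compact set of semisimplifications of tempered parameters. A tempered parameter is determined by its semisimplification [GHS24], so the discrete parameters give isolated points of $\mathcal T$. The function $\gamma(0,\mathrm{Ad}\circ\varphi)$ is finite on $\mathcal T$ and is nonzero exactly at these points. It is therefore continuous.

For $f\in\{f_r^{\mathrm{EP}},f_r^{\mathrm{Wh}}\}$, define a measure on $\mathcal T$ by
$$
\mu_d^f=v_d^{-1}\sum_\sigma\operatorname{tr}(f\mid\mathcal A_\sigma)\,\delta_{(\sigma|_{W_F})^{\mathrm{ss}}}.
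$$
Its total variation is bounded, since $|\operatorname{tr}(f\mid\pi)|\ll\dim\pi^{K_{r+2}}$.

Apply Lemma 2.3 to $z*f$, with $z$ in the Bernstein center. By Stone–Weierstrass, such $z$ are dense in the continuous functions on the compact set of unitary infinitesimal characters of this level. Moreover, $\varphi_\pi$ depends continuously on the infinitesimal character [GL17]. Hence $\mu_d^f$ converges weakly to the pushforward $\mu^f$ of $\operatorname{tr}(f\mid\pi)\,d\mu_{\mathrm{Pl}}(\pi)$.

Theorem C and Lemma 2.4 now give
$$
\mu^{f_r^{\mathrm{EP}}}=\gamma(0,\mathrm{Ad}\circ-)\cdot\mu^{f_r^{\mathrm{Wh}}}.
$$
The parametrization is compatible with parabolic induction and twisting, so the continuous part of Plancherel measure contributes no atoms. Comparing the masses of $\{\varphi\}$ and using Lemma 1.1 gives the first identity of Theorem A. Its left side is positive for large $r$, so $\varphi$ is discrete and the $\gamma$-factor is positive. The second identity follows from Proposition 1.4 and the uniqueness of Whittaker models. ∎

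## 3. Springer theory in arbitrary characteristic

This section is local. We compute the cohomological correspondences between Springer sheaves, and we resolve the sheaf underlying $f_r^{\mathrm{Wh}}$ by Springer sheaves. We end with the vanishing statement that will extend the creation operator across $0$.

**3.1.** Let $J$ be a parahoric subgroup, and let $LG^\circ$ be the neutral component of the loop group. Consider the two maps
$$
\mathsf q,\mathsf p:(LG\times LG^\circ)/(J\times J)\to LG/\mathrm{Ad}\,J
$$
sending $(\gamma,g)$ to $\gamma$ and to $g\gamma g^{-1}$. For constructible complexes $A,A'$ of bounded support, put
$$
\operatorname{Hom}^\natural(A,A')=\varinjlim R\operatorname{Hom}(\mathsf q^*A,\mathsf p^!A'),
$$
where $g$ is confined to larger and larger Schubert varieties. After bounding $\gamma$ and $g$, the two maps are proper and finitely presented, and everything is computed on finite type truncations, as in [BKV22].

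We call classes in $\operatorname{Hom}^\natural$ *correspondences*. They can be composed, and those supported on $g\in J$ are ordinary morphisms. By proper base change, $\operatorname{Hom}^\natural$ is unchanged if we push $A$ and $A'$ forward to a larger parahoric level.

**3.2.** Take $J=I$ and $r\geq0$. Say that $\gamma\in I_r$ is *regular* if no root is trivial on its image in $I_r/I_{r+}$. Regular elements are dense for every $p$, because $G$ is adjoint. We let $\mathfrak a$ act in degree $2$ by Chern classes.

**Proposition.**

1. *The constant sheaves $\mathbf 1_{I_r}$ and $\mathbf 1_{I_{r+}}$ have no self-correspondences of negative degree.*
2. *There is a homomorphism $\mathbb C[W_{\mathrm{aff}}]\ltimes\operatorname{Sym}\mathfrak a\to\operatorname{End}^\natural(\mathbf 1_{I_r})$ that is bijective in degree $0$. Correspondences of degree $0$ or $2$ are determined by their restrictions to the regular locus.*
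3. *Restriction gives an isomorphism $\mathbb C[W_{\mathrm{aff}}]\ltimes\operatorname{Sym}\mathfrak a\cong\operatorname{End}^\natural(\mathbf 1_{I_{r+}})$. Under it, $\mathbb C[W_\tau]\ltimes\operatorname{Sym}\mathfrak a$ consists of the correspondences supported on $G_\tau$.*

*Proof.* Stratify by the Bruhat cell of $g$. For $\mathbf 1_{I_r}$, the stratum indexed by $w$ is
$$
Z_w=(I_r\cap w^{-1}I_rw)/\mathrm{Ad}(I\cap w^{-1}Iw).
$$
Both intersections have codimension equal to the length of $w$. So $Z_w$ is smooth, $\mathsf p$ has relative dimension $0$ on it, and it contributes $H^*(Z_w)$. This is $H^*(BT)$, or $H^*(T\times BT)$ if $r=0$. For $\mathbf 1_{I_{r+}}$, it is always $H^*(BT)$. This proves (1), and shows that the closures of the strata form a basis in degree $0$.

A regular element is $I$-conjugate into $T(\overline\kappa[\![t]\!])$. Thus $W_{\mathrm{aff}}$ acts on the regular locus, and over it the $Z_w$ are the disjoint graphs of this action. Restriction to the regular locus is injective on $H^0(Z_w)$ and $H^2(Z_w)$. Send $w$ to the class of the closure of $Z_w$. The relations can then be checked on the regular locus, which proves (2).

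The condition $\gamma\in I_{r+}$ is preserved by the correspondences, and it cuts each $Z_w$ transversally. So the map in (3) is triangular for the Bruhat order, with isomorphisms on the diagonal. ∎

**3.3.** Let $\mathrm{Spr}$ be the pushforward of $\mathbf 1_{I_{r+}}$ to level $K$. For $r\geq1$, it is the Springer sheaf on the nilpotent cone of $\mathfrak g=K_r/K_{r+1}$. By the decomposition theorem and Proposition 3.2, $\mathrm{Spr}[2m]$ is semisimple perverse, with one simple summand $\mathrm{Spr}_\rho[2m]$ for each $\rho\in\mathrm{Irr}(W)$.

The group $W$ acts on the stalk $H^*(G/B)$ compatibly with Chern classes, hence by $\mathrm{sgn}$ in top degree. So $\mathrm{Spr}_{\mathrm{sgn}}=\mathbf 1_{K_{r+1}}[-2m](-m)$. Likewise, at level $G_\tau$, the sign summand is $\mathbf 1_{G_{\tau,r+}}[-2m_\tau](-m_\tau)$, where $q^{m_\tau}=[I_{r+}:G_{\tau,r+}]$.

For the rest of this section, assume $r\ge1$.

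**Lemma.** *Every $G$-equivariant constructible complex $A$ on the nilpotent cone is canonically a direct sum $A'\oplus A''$, where $A'$ is an iterated extension of shifts of the $\mathrm{Spr}_\rho$, and $A''$ is orthogonal to $\mathrm{Spr}$ on both sides.*

*Proof.* The module $\operatorname{Hom}^*(\mathrm{Spr},A)$ has a finite projective resolution over $\mathbb C[W]\ltimes\operatorname{Sym}\mathfrak a$. Realizing it by successive cones gives a triangle $A'\to A\to A''$ with $\operatorname{Hom}^*(\mathrm{Spr},A'')=0$. By adjunction, one of the two hyperbolic restrictions of $A''$ to $\mathfrak t$ vanishes. By Braden's theorem [Bra03], so does the other. Hence $\operatorname{Hom}^*(A'',\mathrm{Spr})=0$, and the triangle splits. ∎

We call $A'$ the *Springer summand* of $A$.

**3.4.** Let $\delta_\psi$ be the Artin–Schreier sheaf of $-\xi_0$ on $\mathfrak n$. Let $\Gamma$ be its $!$-pushforward along $G\times^N\mathfrak n\to\mathfrak g$, and let $P$ be the Springer summand of $\Gamma[n]$.

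**Proposition.** *The graded pieces of the perverse filtration of $P$ are*
$$
P_j=\mathrm{Spr}_{\wedge^j\mathfrak a}[-j](-j),\qquad 0\le j\le n.
$$
*The connecting maps $P_{j+1}[-1]\to P_j$ are nonzero, and $P$ has the same trace function as $\Gamma[n]$.*

*Proof.* The functional $\xi_0$ is nonzero on $\mathfrak n\cap w\mathfrak n$ unless $w$ is the longest element. So only the open Bruhat cell contributes to the hyperbolic restriction of $\Gamma$, and $T$ acts freely on that cell of $G/N$. It follows that $\operatorname{Hom}^*(\mathrm{Spr},\Gamma)$ and $\operatorname{Hom}^*(\Gamma,\mathrm{Spr})$ are $1$-dimensional.

Let $W$ act on the first space by $\epsilon$. The Koszul resolution builds $P$, up to shift, from the $\mathrm{Spr}_{\epsilon\otimes\wedge^j\mathfrak a}[-j]$, with nonzero connecting maps. The projection to the last piece spans the second space. But the trace map on the stalk $R\Gamma_c(G/N)$ is a nonzero map $\Gamma[n]\to\mathrm{Spr}_{\mathrm{sgn}}[-n](-n)$. So $\epsilon$ is trivial and $P_n$ is as stated. The other twists follow from the Frobenius equivariance of the connecting maps.

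For the last assertion, use the inner product $\#G(\kappa)^{-1}\sum_{\mathfrak g(\kappa)}$ on trace functions. The number $\langle\Gamma,\Gamma\rangle$ counts the $N(\kappa)$-double cosets that intertwine $\xi_0|_{\mathfrak n}$. As for Gelfand–Graev characters, these correspond to points of the centers of the standard Levi subgroups. These centers are tori, so there are $\sum_j\binom nj(q-1)^j=q^n$ of them.

The Bruhat argument above also gives $\langle\Gamma,\mathrm{Spr}_\rho\rangle=0$ for $\rho\neq\mathrm{sgn}$, while $\langle\Gamma,\mathrm{Spr}_{\mathrm{sgn}}\rangle=1$. Thus $\langle\Gamma[n],P\rangle=q^n$. The complement of $P$ has vanishing hyperbolic restriction, so its trace function is orthogonal to that of $P$. It therefore has norm $0$. ∎

**3.5.** Let $C$ be the intersection of the Schubert variety of $\widehat{\mathfrak g}$ with the big cell $\ker(G[u^{-1}]\to G)$. Let $\varepsilon:C\to\mathfrak g$ be the coefficient of $u^{-1}$, and let $\delta_0$ be the skyscraper sheaf at $0\in\mathfrak g$.

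**Lemma.** *Every $G$-equivariant map $\delta_0\to\varepsilon_!\mathrm{IC}_C(1)[2]$ becomes zero after additive convolution with $\delta_\psi$.*

*Proof.* The adjoint representation is small, so $\varepsilon(C)$ is nilpotent in characteristic $0$ [AH13, Theorem 1.1]. By specialization, the same holds in characteristic $p$.

Next, $\varepsilon^{-1}(0)$ is a point. Otherwise it would contain a curve stable under $T$ and loop rotation. Such a curve joins the base point to $u^{j\alpha^\vee}$ with $j\ge2$, and $j\alpha^\vee$ is not a weight of $\widehat{\mathfrak g}$. Since loop rotation contracts $C$, the map $\varepsilon$ is finite. Hence the Springer summand $A$ of $\varepsilon_!\mathrm{IC}_C$ is a sum of sheaves $\mathrm{Spr}_\rho[2m]$ with $\rho\neq\mathrm{sgn}$. Our map factors through $A$.

By Fourier transform, $R\operatorname{Hom}(\delta_\psi,A*\delta_\psi)$ is, up to shift and sign, the cohomology of $\widehat A$ on $\xi_0+\mathfrak n^\perp$. Scaling combined with $\rho^\vee$ contracts this space to $\xi_0$, so the cohomology is the stalk $\widehat A_{\xi_0}$. By Lemma 1.2, the stalk of $\widehat{\mathrm{Spr}}$ at $\xi_0$ is $1$-dimensional. It comes from $\mathrm{Spr}_{\mathrm{sgn}}$, whose transform is constant. Thus $\widehat A_{\xi_0}=0$. ∎

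**3.6.** At a geometric point above $\infty$, let $\delta_\chi$ be the character sheaf of $\chi^{-1}$ on $I^+$. Let $P_\infty$ be its $!$-average under $T$-conjugation.

**Lemma.** *We have $\operatorname{End}^\natural(P_\infty)=\mathbb C$.*

*Proof.* The Fourier transform of $P_\infty$ is the constant sheaf on a closed free $T$-orbit. So its ordinary endomorphisms are $\mathbb C$, and it is also a shifted $*$-average. For $w\ne1$ in $W_{\mathrm{aff}}$, no affine generic character agrees with the $w$-conjugate of another on $I^+\cap wI^+w^{-1}$ [GR10, §9]. Hence the other Bruhat strata contribute $0$. ∎

## 4. Traces of Hecke functors

We now lift traces on $\mathcal A$ to cohomology groups and construct operators on them. Each operator comes from a correspondence defined on formal neighborhoods of finitely many points, which will let us compare operators using §3.

**4.1.** Let $z\subset U$ be finite, and let $\Phi$ be an external product of irreducible Satake sheaves at the points of $z$. Consider the stack $\mathcal M$ of pairs $(E,\gamma)$, where $E$ is a $G$-bundle on $X$ with an Iwahori structure at $\infty$, and $\gamma$ is an automorphism of $E$ away from $S\cup z$. For a complex $A$ on $K/\mathrm{Ad}\,K$, put
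$$
\mathcal F(A,\Phi)=A(\gamma_0)\otimes P_\infty(\gamma_\infty)\otimes\Phi(\gamma_z),\qquad M(A,\Phi)=H_c^*(\mathcal M,\mathcal F(A,\Phi)).
$$
By 2.1, only finitely many underlying bundles contribute. Bundles with an $I^+$-structure have unipotent automorphism groups, so $M(A,\Phi)$ is finite-dimensional. If $f_A$ is the trace function of $A$ divided by $\operatorname{vol}K$, the Lefschetz formula gives
$$
\operatorname{tr}(\mathrm{Frob}\mid M(A,\Phi))=\operatorname{tr}(f_A\otimes\Phi\mid\mathcal A). \tag{4.1}
$$

**Lemma.** *For fixed $A$, the degrees in which $M(A,\Phi)$ is nonzero are bounded independently of $\Phi$.*

*Proof.* Let $Y$ be the stack of bundles with level $I^{++}$ at $\infty$ and sufficiently deep level at $0$. Let $\mathcal B$ be an irreducible $\chi$-equivariant perverse sheaf of weight $0$ on $Y$. Its Hecke transform $\Phi*\mathcal B$ is pure of weight $0$.

By 2.2, over every finite extension of $\kappa$, the Hecke operator $\Phi$ has norm at most the dimension of the corresponding representation. So the trace functions of $\Phi*\mathcal B$ have bounded $L^2$-norm. By the orthogonality relations for pure perverse sheaves, $\Phi*\mathcal B$ has no perverse cohomology in positive degrees. By duality, it is perverse.

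Thus $\Phi$ is $t$-exact on mixed $\chi$-equivariant complexes, all of which are supported on a fixed open substack of finite type. Applying it to $\chi$-averages of skyscraper sheaves bounds the degrees of the stalks of its kernel on $Y\times Y$. Finally, $M(A,\Phi)$ is obtained by integrating this kernel against $A$ over a fixed finite type stack with unipotent stabilizers. ∎

**4.2.** Let $x=(x_1,\dots,x_k)$ be moving points of $X$, which we call *legs*. Write $\mathfrak M_k\to X^k$ for the stack of pairs $(E,\gamma)$, where $E$ lives on the formal neighborhood of $S\cup z\cup x$, and $\gamma$ lives on the punctured neighborhood. As in 3.1, modifications of $E$ along $S\cup x$ in the neutral component define maps $\mathsf p,\mathsf q$, and hence correspondences $\mathsf p_!\mathsf q^*\mathcal F\to\mathcal F'$. By Beauville–Laszlo gluing and base change, these act on the cohomology of the global stacks.

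The correspondences from $\mathcal F(A,\Phi)$ to $\mathcal F(A',\Phi)$ form a complex of sheaves $\mathcal H_k(A,A')$ on $X^k$. A class in $H^*(X^k,\mathcal H_k)$ gives an element of
$$
\operatorname{Hom}(M(A,\Phi),M(A',\Phi))\otimes H^*(X^k),
$$
and we write $\int$ for its integral over $X^k$.

The sheaves $\mathcal F(A,\Phi)$ are smooth pullbacks from $\mathfrak M_0\times X^k$. Hence, for a geometric point $s$ of $S$ and for the diagonal $\Delta\subset X^2$, base change and Lemma 3.6 give
$$
i_s^!\mathcal H_1(A,A')(1)[2]=\operatorname{Hom}^\natural(A,A')\otimes R\operatorname{End}(\Phi(\gamma_z)),\qquad i_\Delta^!\mathcal H_2(1)[2]=\mathcal H_1. \tag{4.2}
$$
The last tensor factor lies in nonnegative degrees and equals $\mathbb C$ in degree $0$.

We work in stable $\infty$-categories. Thus, when two maps are canonically identified off a closed subset, their difference is a well-defined class with supports.

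**4.3.** Write $S_{V,x}$ for the Satake kernel of a representation $V$ of $\widehat G_{\mathrm{ad}}$ at a leg $x\in U$. Allowing $\gamma$ a pole at $x$, we may form $\mathcal F(A,S_{V,x}*\Phi)$, and similarly with several legs.

Factor $\gamma$ into two modifications and exchange them cyclically. This gives a correspondence from $\mathcal F(A,S_{V,x}*\Phi)$ to $\mathcal F(A,\Phi*S_{V,x})$. Composing with the commutativity constraint gives the *rotation* $g_V$ of $\mathcal F(A,S_{V,x}*\Phi)$.

Rotations are natural in $A$, $V$, and $\Phi$. They commute with each other, and $g_{V\otimes V'}=g_Vg_{V'}$. By Peter–Weyl, every equivariant regular function $\theta:\widehat G_{\mathrm{ad}}\to\operatorname{Hom}(V,V')$ therefore gives a correspondence $\theta(g)$ that changes the label of the leg from $V$ to $V'$.

In particular, invariant functions give a ring homomorphism
$$
R\mapsto D_R\in H^0(U,\mathcal H_1(A,A)).
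$$
Away from $z$, the class $D_V$ is the Lefschetz–Verdier class of $\gamma$ acting on $S_V$. On the locus where $\gamma$ is regular at $x$, it equals $\sum_\mu\dim V_\mu\cdot e^\mu$, where $e^\mu$ is modification of the underlying $T$-bundle by $\mu\cdot x$. Indeed, we may compute at an element of $T(\overline\kappa)$. It has order prime to $p$, so its local terms are traces on stalks [Var20], and these are the weight multiplicities.

**4.4.** We have $\operatorname{Hom}^2(S_{\mathbf 1},S_V(1))=\operatorname{Hom}_{\widehat G}(\widehat{\mathfrak g},V)$ [BF08]. Let
$$
a:S_{\mathbf 1}\to S_{\widehat{\mathfrak g},x}(1)[2]
$$
correspond to the identity. It creates a leg, which we always insert on the left.

**Lemma.** *There is an invariant tensor $\Omega\in\widehat{\mathfrak g}\otimes\widehat{\mathfrak g}$ with the following property. Let $\partial\theta$ be the derivative of $\theta$ along invariant vector fields, contracted with $\Omega$. If $\theta$ acts on a leg $y$, then*
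$$
a\circ\theta(g)-\theta(g)\circ a=\Delta_*\big((\partial\theta)(g)\big)
$$
*as classes supported on $x=y$.*

*Proof.* The maps $a*\mathrm{id}$ and $\mathrm{id}*a$ from $S_{V,y}$ to the fusion product are canonically identified off the diagonal. Their difference is therefore a class with supports, that is, an equivariant map $r_V:V\to\widehat{\mathfrak g}\otimes V$. It is natural in $V$. Moving $a$ past two factors in turn shows that $r_{V\otimes V'}=r_V\otimes1+1\otimes r_{V'}$. So $r_V$ is the action of an invariant tensor.

The cyclic exchange is natural for all maps of kernels. Hence $g_V$ fails to commute with $a$ only through the commutativity constraint, and the failure is $g_V\circ r_V$ up to sign. This proves the formula for matrix coefficients, and so for all $\theta$. ∎

**4.5.** Let $c$ be the first Chern class of $\det R\Gamma(X,\operatorname{ad}E)$. The class $\eta=\mathsf p^*c-\mathsf q^*c$ is that of a relative determinant, so it is defined on the stacks of 4.2.

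Fix an invariant function $R=\sum_\mu n_\mu e^\mu$, and put $\nu=\eta D_R$. Multiplication by $\eta$ is a degree $2$ endomorphism of $S_{V,x}$. Since $H^2(U)=0$, it factors as $a*\mathrm{id}$ followed by an equivariant map $\widehat{\mathfrak g}\otimes V\to V$. Thus over $U$ we have
$$
\nu=\beta(g)\circ a \tag{4.3}
$$
for an equivariant function $\beta:\widehat G_{\mathrm{ad}}\to\widehat{\mathfrak g}^*$. Let $v$ be the vector field obtained by contracting $\beta$ with $\Omega$. Lemma 4.4 gives
$$
[\nu(x),D_{R'}(y)]=\Delta_*D_{vR'}. \tag{4.4}
$$

We compute $v$ on the regular locus. For $\omega\in\mathfrak a$, let $\omega(y)$ be the corresponding Chern class of the $T$-bundle at $y$. Since $e^\mu(x)$ twists this bundle by $\mu\cdot x$, we have
$$
[\omega(y),e^\mu(x)]=\epsilon\,\langle\omega,\mu\rangle\,\Delta_*e^\mu \tag{4.5}
$$
for a fixed sign $\epsilon$. On $e^\mu(x)$, the class $\eta$ equals $\mu^*(x)$ plus a class from $X$, where $\mu^*=\pm\sum_\alpha\langle\alpha,\mu\rangle\alpha$. Therefore
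$$
v(e^{\mu'})=\epsilon\sum_\mu n_\mu\langle\mu^*,\mu'\rangle e^{\mu+\mu'}.
$$
So $v$ is the gradient of $R$ for a nondegenerate invariant form.

Let $\mathfrak m$ be the ideal of invariant functions that vanish at $1$. *From now on, choose $R$ to agree with $\frac12|\log g|^2$ to high order at $1$.* Then $v$ is the Euler vector field to high order, and so
$$
vR\equiv2R\bmod\mathfrak m^2,\qquad(\partial\beta)(1)=\mathrm{id},\qquad\epsilon\sum_\mu n_\mu\langle\omega,\mu\rangle\mu^*=\omega. \tag{4.6}
$$

**4.6.** We now extend the creation operator across $S$. Work with kernels of level $K_{r+1}$ at $0$ and $I^{++}$ at $\infty$, and let $\delta=\delta_\psi\boxtimes\delta_\chi$. Write $j:U\to X$ for the inclusion.

**Proposition.** *The map $a*\mathrm{id}_\delta$ over $U$ extends to a map of kernels over $X$*
$$
\widetilde a:\delta\to j_!(S_{\widehat{\mathfrak g},x}*\delta)(1)[2],
$$
*which is defined over $\kappa$.*

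*Proof.* By adjunction, $a$ extends to a map into the $*$-extension. It suffices to show that the resulting map into the fiber at each $s\in S$ is zero after convolution with $\delta$.

Let $s$ lie above $\infty$, and put $\mathcal K=S_{\widehat{\mathfrak g},x}*\delta_\chi$. The complex $i_s^*j_*\mathcal K$ is $\chi$-equivariant on both sides. As in 3.6, it is supported on $I^+/I^{++}$, so it is determined by its stalk $\mathcal B$ at the base point.

By construction [HNY13], $\mathrm{Kl}=\pi_!(\mathcal K|_{\mathcal C})$ up to shift, where $\pi:\mathcal C\to\mathbb G_m$ is the big cell of the family of affine Grassmannians. The big cell extends over $s$, as a slice through the base point for the action of $I^+/I^{++}$. The composite of the natural maps
$$
\mathcal B=R\Gamma_c(\mathcal C_s,i_s^*j_*\mathcal K)\to i_s^*j_*\pi_!\mathcal K\to R\Gamma(\mathcal C_s,i_s^*j_*\mathcal K)=\mathcal B
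$$
is the identity. The middle term is the inertia cohomology of $\mathrm{Kl}$, which vanishes by 2.2. Hence $\mathcal B=0$.

Now let $s=0$. Since $K_{r+1}$ is pro-unipotent, we may forget equivariance. With $C$ as in 3.5, map $C\times\mathbb A^1$ to the family of affine Grassmannians of level $K_{r+1}$ by
$$
\phi(\gamma,x)=\gamma|_{u=(t-x)/t^{r+1}}.
$$
Over $x\neq0$, this is an open embedding into the Schubert variety at $x$ that preserves the base point. Over $x=0$, it is $\varepsilon:C\to\mathfrak g=K_r/K_{r+1}$, because $2r\geq r+1$.

So the extension of $a$ factors through $\phi_!(\mathrm{IC}_C\boxtimes\overline{\mathbb Q}_\ell)\to j_*S_{\widehat{\mathfrak g},x}$. Its fiber at $0$ then factors through a $G$-equivariant map $\delta_0\to\varepsilon_!\mathrm{IC}_C(1)[2]$. By Lemma 3.5, this is zero after convolution with $\delta_\psi$.

In both cases, the map factors through a mapping complex that is geometrically acyclic. So it is also zero over $\kappa$. ∎

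**4.7.** Restricting $\delta*\Phi$ to the diagonal and forgetting the level structures gives $\mathcal F(\Gamma,\Phi)$, up to a fixed shift and twist. Project $\widetilde a$ to the summand $P$. The result still satisfies Lemma 4.4 for $y\in U$, since the projector commutes with rotations.

Composing with the extension by zero of $\beta(g)$ gives a class
$$
\widetilde\nu\in H^2(X,\mathcal H_1(P,P)(1))
$$
that extends $\nu$. The *number operator* on $M(P,\Phi)$ is $\mathcal N=\int\widetilde\nu$. It commutes with Frobenius.

## 5. An $\mathfrak{sl}_2$-triple

In this section, we evaluate $\operatorname{tr}(\mathrm{Frob}\cdot q^{\mathcal N})$ geometrically. On each $P_j$, the class $\nu$ has a second extension to $X$, which belongs to an $\mathfrak{sl}_2$-triple. The two extensions differ by a local correspondence, which we determine up to nilpotents.

**5.1.** Let $A$ be a direct summand of the pushforward of $\mathbf 1_{I_r}$ or $\mathbf 1_{I_{r+}}$ to level $K$, where $r\ge0$. Examples are $\mathrm{Spr}_\rho$ and $\mathbf 1_{K_r}$. By (4.2) and Proposition 3.2, correspondences of degree $0$ extend uniquely across $S$.

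Thus each $D_{R'}$ extends to $X$. By uniqueness, the extensions are multiplicative in $R'$, and they commute with local correspondences of degree $0$ at the point $0$. We extend $\nu$ as $\eta D_R$. Define operators on $M(A,\Phi)$ by
$$
\mathbf e=\int D_R,\qquad\mathbf h=\int\eta D_R=[c,\mathbf e].
$$

**Lemma.** *For every $x\in X$, the fiber $D_{R'}(x)$ acts on $M(A,\Phi)$ by the scalar $R'(1)$. The lattice $\Lambda$ acts unipotently on $M(\mathrm{Spr},\Phi)$.*

*Proof.* The action is independent of $x$, since $X$ is connected. Above $\infty$, Lemma 3.6 shows that $D_V(x)$ is a scalar, which does not depend on $A$ or $\Phi$. To find it, take $A=\mathbf 1_K$ and $\Phi=1$, and restrict to the locus $\gamma=1$. For $x\in U$, the operator $D_V(x)$ acts on the top cohomology of this locus by the Euler characteristic of $S_V$, which is $\dim V$.

By Proposition 3.2(2) and 4.3, we have $D_V(0)=\sum_\mu\dim V_\mu\cdot e^\mu$. So $\mathbb C[\Lambda]^W$ acts through its augmentation, and $\Lambda$ acts unipotently. ∎

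**5.2. Proposition.** *The operators $\mathbf e$ and $\mathbf h$ belong to an $\mathfrak{sl}_2$-triple, and*
$$
\operatorname{tr}(\mathrm{Frob}\cdot q^{\mathbf h}\mid M(A,\Phi))=\operatorname{tr}(\mathrm{Frob}\mid M(A,\Phi)).
$$
*The eigenvalues of $\mathbf h$ are integers bounded independently of $\Phi$.*

*Proof.* The commutator $[\nu(x),D_R(y)]$ on $X^2$ is supported on the diagonal. By (4.2), it comes from $H^0(X,\mathcal H_1)$, so it is determined over $U$. Hence (4.4) holds on $X^2$, and $[\mathbf h,\mathbf e]=\int D_{vR}$.

By Lemma 5.1 and the vanishing of $H^1(X)$, elements of $\mathfrak m$ give operators with coefficients in $H^2(X)$. So $\mathfrak m^2$ acts by zero, and (4.6) gives $[\mathbf h,\mathbf e]=2\mathbf e$. Since $\mathbf h$ lies in the image of $\operatorname{ad}\mathbf e$, Morozov's lemma provides the triple.

Write $M_k$ for the eigenspaces of $\mathbf h$. Then $\mathbf e^k$ is a Frobenius-equivariant isomorphism $M_{-k}\to M_k[-2k](-k)$. Thus $q^k\operatorname{tr}(\mathrm{Frob}\mid M_k)=\operatorname{tr}(\mathrm{Frob}\mid M_{-k})$ for all $k$, and summing gives the formula. The bound on $k$ follows from Lemma 4.1. ∎

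**5.3.** Let $\mathfrak J$ be the ideal of $\mathbb C[W_{\mathrm{aff}}]\ltimes\operatorname{Sym}\mathfrak a$ generated by the $e^\mu-1$. For $\omega\in\mathfrak a$, the commutator of $\nu$ with the Chern class $\omega(0)$ is supported at $x=0$. By Proposition 3.2(2), we may compute it on the regular locus. Equations (4.5) and (4.6) give
$$
[\nu,\omega]=-\epsilon\sum_\mu n_\mu\langle\omega,\mu\rangle\,\mu^*e^\mu\equiv-\omega\pmod{\mathfrak J}. \tag{5.1}
$$

**Proposition.** *The operator $\mathcal N$ is compatible with the long exact sequences of the perverse filtration of $P$. It induces $\mathbf h+\mathbf n_j$ on $M(P_j,\Phi)$, where $\mathbf n_j$ is a local correspondence of degree $0$ that does not depend on $\Phi$. Modulo $\mathfrak J$, it is a scalar $c_j$, and $c_{j+1}=c_j-1$.*

*Proof.* A *framing* of a complex $A$ is an extension of $\beta(g)\circ a$ from $U$ to $X$, together with the identification over $U$. Since $\beta(g)\circ a$ is natural in $A$, framed complexes form a stable $\infty$-category, on which $\int$ is a natural endomorphism of $M(-,\Phi)$. By (4.2), two framings of $A$ differ by local correspondences of degree $0$, one for each $s\in S$.

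Let $A'\to A\to A''$ be a triangle, with $A$ framed. By (4.2) again, the obstruction to framing the triangle lies in degree $0$ of $\bigoplus_s\operatorname{Hom}^\natural(A',A'')$, and the ambiguity lies in negative degrees. Propositions 3.2 and 3.4 show that $\operatorname{Hom}^\natural(P_i,P_j)$ lies in degrees $\geq j-i$. So the framing $\widetilde\nu$ of $P$ induces unique compatible framings of its truncations and of the $P_j$.

By (4.3), the class $\eta D_R$ also frames $P_j$. Let $\mathbf n_j$ be the difference of the two framings, summed over $s$. Near $S$, neither framing involves $\Phi$, so $\mathbf n_j$ does not depend on $\Phi$. It is scalar modulo $\mathfrak J$ because $\wedge^j\mathfrak a$ is irreducible.

The connecting map $\partial_j:P_{j+1}[-1]\to P_j$ respects the induced framings. Hence
$$
[\nu,\partial_j]+\mathbf n_j\partial_j-\partial_j\mathbf n_{j+1}=0
$$
as a local correspondence. Now $\partial_j$ is a nonzero element of $\mathbb C[W]\otimes\mathfrak a$, and $\nu$ commutes with $W$. Reducing modulo $\mathfrak J$ and using (5.1) gives $-1+c_j-c_{j+1}=0$. ∎

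**5.4.** We next determine $c_n$. Take $\Phi=1$. All our correspondences restrict to the locus $\gamma=1$. For $A=\mathbf 1_{K_r}$, the neutral component of this locus has $1$-dimensional top cohomology. Let $\lambda_r$ be the scalar by which $\mathbf h$ acts on it.

**Lemma.** *We have $c_n=(r+1)m-\lambda_0$.*

*Proof.* We first show that $\lambda_r=\lambda_{r+1}+m$ for all $r\geq0$. The sheaves $\mathbf 1_{I_r}$ and $\mathbf 1_{I_{r+}}$ agree on $\gamma=1$. Let $\mathbf t$ be the projection of the cohomology of this locus to its top degree. It factors through the summand $\mathrm{Spr}_{\mathrm{sgn}}$, so $\mathbf t\mathbf h=\lambda_{r+1}\mathbf t$. The argument of Lemma 5.1 gives $\mathbf te^\mu=\mathbf t$.

Let $\varpi\in\operatorname{Sym}^m\mathfrak a$ be the product of the positive roots. By (5.1),
$$
\mathbf t\varpi\mathbf h=(\lambda_{r+1}+m)\,\mathbf t\varpi.
$$
On the summand $\mathbf 1_{K_r}$, the functional $\mathbf t\varpi$ is a nonzero multiple of the projection to top degree. This proves the claim.

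Now define $\mathbf t$ on $M(P,1)$ in the same way. It factors through $M(P_n,1)$. It is nonzero, because $\gamma=1$ is forced on the open locus of trivial bundles with two opposite flags above $\infty$. Thus $\mathbf t\mathcal N=(\lambda_{r+1}+c_n)\mathbf t$.

On the other hand, over $\gamma=1$, the operator $\mathcal N$ factors through cohomology with coefficients in the stalk of $S_{\widehat{\mathfrak g}}$ at the base point, tensored with $R\Gamma_c(U)[2]$. These coefficients lie in negative degrees, so $\mathbf t\mathcal N=0$. Hence $c_n=-\lambda_{r+1}$. ∎

**5.5. Proposition.** *The eigenvalues of $\mathcal N$ lie in a finite set that does not depend on $\Phi$. With $C_r=(-1)^nq^{r(m-\dim G)}$, we have*
$$
\begin{aligned}
\operatorname{tr}(\mathrm{Frob}\mid M(P,\Phi))&=C_r\operatorname{tr}(f_r^{\mathrm{Wh}}\otimes\Phi\mid\mathcal A),\\
\operatorname{tr}(\mathrm{Frob}\cdot q^{\mathcal N}\mid M(P,\Phi))&=C_r\,q^{-\lambda_0}\operatorname{tr}(f_r^{\mathrm{EP}}\otimes\Phi\mid\mathcal A).
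\end{aligned}
$$

*Proof.* The first formula follows from (4.1) and Proposition 3.4.

The operator $\mathbf n_j$ commutes with $\mathbf e$, so it preserves the filtration by the $\bigoplus_{k\geq k_0}M_k$. By Lemma 5.1, $\mathbf n_j-c_j$ is nilpotent. So for eigenvalues and traces, we may replace $\mathbf h+\mathbf n_j$ by $\mathbf h+c_j$. Proposition 5.2 now gives the assertion on eigenvalues. Since $P_j$ carries the twist $[-j](-j)$ and $c_j+j=c_n+n$, it also gives
$$
\operatorname{tr}(\mathrm{Frob}\cdot q^{\mathcal N}\mid M(P,\Phi))=q^{c_n+n}\sum_j(-1)^j\operatorname{tr}\big(\mathrm{Frob}\mid M(\mathrm{Spr}_{\wedge^j\mathfrak a},\Phi)\big).
$$

Compute the cohomology of the apartment modulo $\Lambda$ using its cells, and tensor with $\mathrm{sgn}$. This gives an identity of virtual representations of $W$:
$$
\sum_j(-1)^j\wedge^j\mathfrak a=(-1)^n\sum_\tau(-1)^{\dim\tau}\operatorname{Ind}_{W_\tau}^W\mathrm{sgn}.
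$$
Since $\Lambda$ acts unipotently on $M(\mathrm{Spr},\Phi)$, the term indexed by $\tau$ contributes the trace of Frobenius on the sign-isotypic part for $W_\tau\subset W_{\mathrm{aff}}$. By 3.3, this is the trace on $\mathcal A$ of $\Phi$ times
$$
q^{m_\tau}\frac{\mathbf 1_{G_{\tau,r+}}}{\operatorname{vol}G_\tau}=\frac{\operatorname{vol}I_{r+}}{\operatorname{vol}G_\tau}\cdot\frac{\mathbf 1_{G_{\tau,r+}}}{\operatorname{vol}G_{\tau,r+}}.
$$
The second formula now follows from Lemma 5.4 and $\operatorname{vol}I_{r+}=q^{-r\dim G-m-n}$. ∎

## 6. The adjoint $L$-function

It remains to evaluate the same trace spectrally. The commutation relation of Lemma 4.4 makes a Koszul complex almost exact, and its Euler characteristic produces the adjoint $L$-function.

**6.1.** Let $M^{(j)}$ be the compactly supported cohomology of
$$
\mathcal F(P,S_{\widehat{\mathfrak g},x_1}*\dots*S_{\widehat{\mathfrak g},x_j}*\Phi)(j)[2j]
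$$
on the global stack over $U^j$. It is finite-dimensional, it carries an action of $\mathfrak S_j$, and $M^{(0)}=M(P,\Phi)$. We have three kinds of operators:

* the map $\widetilde a:M^{(j)}\to M^{(j+1)}$, which creates a leg numbered $0$;
* the maps $b_i:M^{(j)}\to M^{(j-1)}$, which apply $\beta(g)$ to the $i$-th leg and integrate over it;
* for each equivariant $\theta:\widehat G_{\mathrm{ad}}\to\operatorname{End}\widehat{\mathfrak g}$, the operator $\theta_i$ on the $i$-th leg.

The first of these exists only because of Proposition 4.6. Put $\mathcal N=b_0\widetilde a$ on every $M^{(j)}$, which agrees with 4.7 for $j=0$. Operators $b_i$ and $\theta_i$ on distinct legs commute. Integrating Lemma 4.4 gives
$$
\widetilde ab_i-b_i\widetilde a=(\partial\beta)_i,\qquad[\mathcal N,\theta_i]=(v\theta)_i, \tag{6.1}
$$
where in the first relation the new leg takes the place of the $i$-th. Set $\mathcal N_j=\mathcal N+\sum_{i=1}^j(\partial\beta)_i$.

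**Lemma.** *There is a finite filtration of $M^{(j)}$, stable under $\mathcal N$, $\mathfrak S_j$, and Frobenius, on whose graded pieces each $(\partial\beta)_i$ is the identity. The eigenvalues of $\mathcal N$ are nonnegative integers bounded independently of $\Phi$.*

*Proof.* By Lemma 5.1 and the filtration of $P$, the ideal $\mathfrak m$ acts nilpotently on each leg. This holds first on stalks over $U^j$, and hence on $M^{(j)}$.

Suppose $\theta(1)=0$. Then the lower coefficients of the characteristic polynomial of $\theta$ lie in $\mathfrak m$, so $\theta_i$ is nilpotent. Filter $M^{(j)}$ by powers of the nilpotent ideal that these $\theta_i$ generate. Since $v$ vanishes at $1$, this filtration is stable under $\mathcal N$ by (6.1). The first assertion now follows from (4.6).

Let $\Sigma$ be the finite set of Proposition 5.5. Looking at stalks again, we see that $\mathcal N$ has spectrum in $\Sigma$ on every $M^{(j)}$. So $\mathcal N_j$ has spectrum in $\Sigma+j$. By (6.1), the map $b^j:M^{(j)}\to M^{(0)}$ that deletes all legs satisfies $\mathcal Nb^j=b^j\mathcal N_j$. Hence $b^j=0$ for large $j$.

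Finally, $b^j\mathcal N=b^{j+1}\widetilde a$. So on $\operatorname{im}b^j/\operatorname{im}b^{j+1}$, the operator $\mathcal N$ is induced by $\sum_i(\partial\beta)_i$, whose only eigenvalue is $j$. ∎

**6.2.** Let $N_k(\Phi)$ be the trace of Frobenius on the generalized $k$-eigenspace of $\mathcal N$ in $M(P,\Phi)$. Extend $N_k$ linearly to the spherical Hecke algebra of $U$. Define Hecke operators $l_k$ and $l'_k$ through the Satake isomorphism by
$$
\sum_kl_ku^k=\prod_{x\in|U|}\det(1-u^{\deg x}\mathrm{Frob}_x\mid\widehat{\mathfrak g})^{-1}=\Big(\sum_kl'_ku^k\Big)^{-1}.
$$

**Proposition.** *We have $N_k(\Phi)=q^{-k}N_0(l_k\Phi)$ for all $k$.*

*Proof.* Let $\mathsf K_j$ be the sign-isotypic part of $M^{(j)}$. These spaces form a complex with differential $\sum_i(-1)^{i-1}b_i$. By (6.1), the antisymmetrization of $\widetilde a$ is a null-homotopy of the endomorphism $(\mathcal N_j)_j$. So for $k>0$, the generalized $k$-eigenspace of this endomorphism is exact.

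By Lemma 6.1, its $j$-th term has the same Frobenius trace as the generalized $(k-j)$-eigenspace of $\mathcal N$ on $\mathsf K_j$. In particular, it vanishes for $j>k$. The operator $\mathcal N$ is defined on the complexes over $U^j/\mathfrak S_j$ and commutes with taking stalks. By the Lefschetz formula, the trace on the $j$-th term is therefore $(-q)^{-j}N_{k-j}(l'_j\Phi)$. Hence
$$
\sum_{j=0}^kq^{-j}N_{k-j}(l'_j\Phi)=0,
$$
and the proposition follows by induction on $k$. ∎

**6.3.** *Proof of Theorem C.* Choose $k_0$ so large that $N_k=0$ for $k>k_0$, and that $l_k$ kills $\mathcal A^{K_{r+2}}$ for $k>k_0$. Put
$$
L_0=\sum_{k\le k_0}l_k,\qquad L_1=\sum_{k\le k_0}q^{-k}l_k.
$$
These act on $\mathcal A_\sigma^{K_{r+2}}$ by $L^S(0,\mathrm{Ad}\circ\sigma)$ and $L^S(1,\mathrm{Ad}\circ\sigma)$. Proposition 6.2 gives
$$
\sum_kN_k(L_0\Phi)=N_0(L_0L_1\Phi)=\sum_kq^kN_k(L_1\Phi).
$$
By Proposition 5.5, this says that
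$$
\operatorname{tr}(f_r^{\mathrm{Wh}}\otimes L_0\Phi\mid\mathcal A)=q^{-\lambda_0}\operatorname{tr}(f_r^{\mathrm{EP}}\otimes L_1\Phi\mid\mathcal A) \tag{6.2}
$$
for all $\Phi$.

We next show that $q^{-\lambda_0}=C_\infty$. Repeat the argument with $\mathbf 1_K$ in place of $P$, treating $0$ as an ordinary point of the open curve. Only the half of Proposition 4.6 at $\infty$ is needed. The filtration has one step, and the argument of Lemma 5.4 gives $\mathcal N=\mathbf h-\lambda_0$. The analogue of (6.2) is then
$$
L^{\infty}(0,\mathrm{Ad}\circ\sigma)=q^{-\lambda_0}L^{\infty}(1,\mathrm{Ad}\circ\sigma)
$$
for every $\sigma$ occurring in $\mathcal A^K$. This space is nonzero, since some bundle with an $I^+$-structure has no nontrivial automorphisms. Comparing with (2.1) gives $q^{-\lambda_0}=C_\infty$.

Finally, a parameter with Zariski dense image is determined up to conjugacy by its Hecke eigenvalues [BHKT19, Proposition 6.4]. So we can choose $\Phi$ to act on $\mathcal A^{K_{r+2}}$ as the projector onto $\mathcal A_\sigma^{K_{r+2}}$. Substitute (2.1) into (6.2), and cancel the nonzero number $C_\infty L^S(1,\mathrm{Ad}\circ\sigma)$. This proves Theorem C, and with it Theorem A. ∎
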